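\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\la{\lambda}
\def\al{\alpha}
\def\de{\delta}
\def\ve{\varepsilon}
\def\ups{\upsilon}
\def\bla{{\boldsymbol\lambda}}
\def\bups{{\boldsymbol\upsilon}}
\def\ii{\mathrm{i}}
\def\cc{\mathbb C}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\cB{\mathcal B}
\def\cC{\mathcal C}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cI{\mathcal I}
\def\fk{\mathfrak k}
\def\fh{\mathfrak h}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Asymptotics of Kronecker coefficients with few rows}
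\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a product formula which approximates the Kronecker coefficient of three partitions with $\Theta(d)$ rows and $n=\Omega(d^3)$ squares, and we compute the correction up to a factor $1+o(1)$. The formula holds whenever the maximum entropy array with these margins has entries of the same order, and it has a version with one shape transposed. As applications, we prove a conjecture of Pak and Panova on rectangular shapes, locate the threshold for positivity in the transposed case, and extend the estimates to skew shapes.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

For a partition $\la\vdash n$ with $d$ rows, the \emph{hook-length formula} writes the number of standard Young tableaux as a multinomial coefficient, corrected by one factor for every pair of rows:
\begin{equation}\label{eq:hlf}\tag{HLF}
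f^\la \,=\, \binom{n}{\la_1,\ldots,\la_d}\,\prod_{i<j}\frac{\la_i-\la_j+j-i}{\la_i+j-i}\,.
\end{equation}
Morales, Pak and Panova~\cite{MPP} showed that products of hooks remain accurate for skew shapes, where they are no longer exact. They were after the lower order terms, since these are needed to estimate structure constants \cite[\S8.3, \S13.6]{MPP}. For skew tableaux this program has advanced a long way (see~\cite{MPT,Tey}). Much less is known for the \emph{Kronecker coefficients} $g(\la,\mu,\nu)$, the multiplicities in tensor products of irreducible $S_n$-modules. Even deciding their positivity is NP-hard~\cite{IMW}.

There are asymptotic results at two extremes. When the number of rows is fixed, $g$ is piecewise quasipolynomial (see~\cite{BVW}). When there are about $\sqrt n$ rows and columns, one compares $g$ with $f^\la f^\mu f^\nu/n!$, see~\cite{PPY}. Slonim~\cite{Slo} recently proved that this estimate is correct up to a constant factor for shapes of nearly maximal dimension, for three staircases, and for three squares.

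Between the extremes, the dimensions give the wrong answer. Take $\la=(d^2)^d$, so that $n=d^3$ and $(f^\la)^3/n!=e^{n+o(n)}$. Pak and Panova~\cite{PP} proved that $g(\la,\la,\la)\le 4^n$ by counting contingency arrays, and conjectured that this is tight up to lower order terms. The best lower bound we can extract from the literature is $\exp\Omega(n^{2/3}\log n)$, by~\cite{Slo} and monotonicity~\cite{Man}. In this paper we find an analogue of~\eqref{eq:hlf} for Kronecker coefficients in this regime and in all denser ones.

\smallskip

Let $\bla=(\la^1,\la^2,\la^3)$ be partitions of $n$ with exactly $d_1,d_2,d_3$ rows, and let $d=\max d_a$. We treat two coefficients at once, indexed by a sign $\ve=\pm1$:
$$
g_+(\bla):=g(\la^1,\la^2,\la^3),\qquad g_-(\bla):=g\bigl(\la^1,\la^2,(\la^3)'\bigr).
$$
Let $\cC=[d_1]\times[d_2]\times[d_3]$. A real array $(z_u)_{u\in\cC}$ has \emph{margins} $\bla$ if $\sum_{u_a=i}z_u=\la^a_i$ for all $a$ and~$i$. Put
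$$
\varphi_\ve(t)\,:=\,\ve(1+\ve t)\log(1+\ve t)-t\log t .
$$
The \emph{typical array} $z$ maximizes $\sum_u\varphi_\ve(z_u)$ among arrays with margins $\bla$ and with $z_u\ge 0$, $1+\ve z_u\ge0$. Denote the maximum by~$\Phi$, and let $\tau=\max\{1,\max_u z_u\}$. Following~\cite{BH2}, we call $\bla$ \emph{$\de$-tame} if $z$ exists and
$$
d_a\ge \de d,\qquad z_u\ge\de\tau,\qquad 1+\ve z_u\ge \de\tau \qquad\text{for all $a$ and $u$.}
$$
For $\ve=1$, this holds for instance when the $d_a$ are comparable, $n=\Omega(d^3)$, and in each shape the first row is at most $5/4$ times the last (Proposition~\ref{p:tame}).

Let $q^a_{ij}=\sum z_u(1+\ve z_v)$, summed over all $u,v\in\cC$ which have $u_a=i$, $v_a=j$, and agree in the other two coordinates. Let $B$ be the matrix of the quadratic form
$$
\sum_{u\in \cC}\, z_u(1+\ve z_u)\bigl(t^1_{u_1}+t^2_{u_2}+t^3_{u_3}\bigr)^2,\qquad\text{where } t^1_1=t^2_1=0.
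$$
Our product formula is
\begin{equation}\label{eq:F}\tag{$\ast$}
F_\ve(\bla)\,:=\,\frac{e^{\Phi}}{\sqrt{\det(2\pi B)}}\;\prod_{a=1}^3\;\prod_{1\le i<j\le d_a}\frac{\la^a_i-\la^a_j+j-i}{q^a_{ij}}\,.
\end{equation}
The first factor is the Gaussian approximation~\cite{BH1} to the number of contingency arrays. It takes the place of the multinomial coefficient in~\eqref{eq:hlf}.

\begin{theorem}\label{t:main}
Fix $\de>0$ and $\ve=\pm1$. Uniformly over all $\de$-tame triples, we have
$$
g_\ve(\bla)\,=\,F_\ve(\bla)\,e^{\Theta(\bla)+o(1)}\qquad\text{as } d\to\infty,
$$
where $\Theta(\bla)=O(d)$ is the explicit rational function of the typical array given by~\eqref{eq:Theta}.
\end{theorem}

Here $\log F_\ve$ has order at least $d^3$, so the product alone already determines the terms of orders $d^3$, $d^2\log d$, $d^2$ and $d\log d$. No gaps between the rows are required, and for $\ve=1$ there is no upper bound on~$n$. The case of three equal rectangles settles the conjecture above.

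\begin{theorem}\label{t:rect}
Let $\la=(m^d)$ and $\al=m/d^2$. Suppose that $\al\ge\de$, and also that $\al\le1-\de$ if $\ve=-1$. Then
$$
\log g_\ve(\la,\la,\la)=\varphi_\ve(\al)\,d^3-\frac32\,d^2\log d-\frac94\,d^2-\frac{3d^2-2}{2}\log\bigl(\al(1+\ve\al)\bigr)+O(d).
$$
In particular, for $\la=(d^2)^d$ and $n=d^3$ we have
$$
g(\la,\la,\la)\,=\,4^n\,\bigl(2e^{3/2}d\bigr)^{-3d^2/2}\,e^{O(d)}.
$$
\end{theorem}

In the transposed case, positivity is decided by a linear program, except in a thin boundary layer.

\begin{theorem}\label{t:pos}
Fix $\de>0$. Suppose that $d$ is large enough and that $d_a\ge\de d$ for all~$a$. If some real array with margins $\bla$ has all entries in $[\de,1-\de]$, then $g_-(\bla)>0$. If no real array with margins $\bla$ has all entries in $[0,1]$, then $g_-(\bla)=0$.
\end{theorem}

The proof of Theorem~\ref{t:main} writes $g_\ve$ as an integral over three unitary groups. We integrate against a highest weight matrix coefficient instead of a character, which gives a nondegenerate saddle point whatever the gaps between the rows. Two difficulties remain. The dimension of the integral is as large as the large parameter, and the integrand oscillates so much that absolute values lose a factor exponential in~$d$. We remove the oscillation by moving the contour along an explicit quadratic vector field.

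Section~\ref{s:arrays} collects the facts on typical arrays, and Section~\ref{s:int} sets up the integral. We estimate it away from the identity in Section~\ref{s:far} and near the identity in Section~\ref{s:near}. Rectangles and skew shapes are treated in Sections~\ref{s:rect} and~\ref{s:skew}. Sources of the method and its limitations are discussed in Section~\ref{s:fin}.

\section{Contingency arrays}\label{s:arrays}

\subsection{Notation}
We refer to~\cite{EC2} for partitions and symmetric functions. Positive constants $c,C$ and all implied constants depend only on~$\de$, and $d$ is assumed to be large in terms of~$\de$. We write $s\asymp t$ for $ct\le s\le Ct$, and $\ii=\sqrt{-1}$. For a matrix $X$, let $\|X\|_p$ be its Schatten $p$-norm. We abbreviate the operator norm to $\|X\|$ and the Frobenius norm to~$|X|$.

Let $D=d_1d_2d_3$ and $V=\cc^{d_1}\otimes\cc^{d_2}\otimes\cc^{d_3}$. Arrays are viewed as diagonal operators on~$V$. By Schur--Weyl duality, $g_\ve(\bla)$ is the multiplicity of the $GL_{d_1}\times GL_{d_2}\times GL_{d_3}$-module $V_{\la^1}\otimes V_{\la^2}\otimes V_{\la^3}$ in $\Sym^nV$ for $\ve=1$, and in $\Lambda^nV$ for $\ve=-1$. The corresponding weight space has dimension $T_\ve(\bla)$, the number of nonnegative integer arrays (resp.\ $0/1$ arrays) with margins~$\bla$. Thus $g_\ve\le T_\ve$.

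\subsection{The typical array}
Suppose some array with margins $\bla$ has $z_u>0$ and $1+\ve z_u>0$ for all~$u$. Since $\varphi'_\ve(t)=\log\frac{1+\ve t}{t}$ is infinite at the endpoints, so does the typical array. By Lagrange multipliers, there are $x^a_i>0$ with
$$
w_u\,:=\,\frac{z_u}{1+\ve z_u}\,=\,x^1_{u_1}x^2_{u_2}x^3_{u_3}.
$$
Write $x^{\bla}=\prod_{a,i}(x^a_i)^{\la^a_i}=\prod_u w_u^{z_u}$. Since $1+\ve z_u=(1-\ve w_u)^{-1}$, we have
\begin{equation}\label{eq:Phi}
e^{\Phi}\,=\,x^{-\bla}\det(1-\ve w)^{-\ve}.
\end{equation}
Expanding the determinant as a series in $x$ recovers the known bounds~\cite{Bar,PP}
\begin{equation}\label{eq:upper}
g_\ve(\bla)\,\le\, T_\ve(\bla)\,\le\, e^\Phi.
\end{equation}
If $u$ and $v$ differ only in that $u_a=i$ and $v_a=j$, then
\begin{equation}\label{eq:diff}
z_u-z_v\,=\,\bigl(1-x^a_j/x^a_i\bigr)\,z_u(1+\ve z_v).
\end{equation}
Summing over such pairs shows that $x^a_1\ge x^a_2\ge\cdots$.

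\subsection{Tame triples}
Put $\al=n/D$ and $R_a=\la^a_1/\la^a_{d_a}$.

\begin{proposition}\label{p:tame}
Suppose that $d_a\ge\de d$ for all~$a$. In each of the following cases $\bla$ is $\de'$-tame, where $\de'>0$ depends only on~$\de$:
\begin{enumerate}
\item $\ve=1$, $\al\ge\de$, and $\prod_a\frac{R_a+\al}{1+\al}\le(1+1/\al)^{1-\de}$;
\item $\ve=-1$, and some real array $z'$ with margins $\bla$ has entries in $[\de,1-\de]$.
\end{enumerate}
\end{proposition}

Since $\log(1+1/\al)\ge1/(1+\al)$, the last inequality in~(1) holds whenever $R_a\le5/4$ and $\de\le1/4$. In~(2) one can try the array $z'_u=\la^1_{u_1}\la^2_{u_2}\la^3_{u_3}/n^2$.

\begin{proof}
(1) Sum~\eqref{eq:diff} with $i=d_a$ and $j=1$. Both $z_u$ and $z_v$ increase with the product of the other two variables~$x$, and the mean of $z_v$ is at least~$\al$. Chebyshev's sum inequality gives
$$
\la^a_1-\la^a_{d_a}\,\ge\,\bigl(x^a_1/x^a_{d_a}-1\bigr)\,\la^a_{d_a}(1+\al),
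$$
that is, $x^a_1/x^a_{d_a}\le(R_a+\al)/(1+\al)$. Hence $\log w_u$ varies by at most $(1-\de)L$, where $L=\log(1+1/\al)$. The mean of $z$ is $\al$, so $-L$ lies between the extreme values of $\log w_u$. Therefore $\de L\le-\log w_u\le2L$, and $z_u\asymp1/L\asymp\al$.

(2) The array $\theta_u=\log w_u$ is a sum of three functions of one coordinate each, so $\sum(z_u-z'_u)\theta_u=0$. On the other hand, $(z_u-z'_u)\theta_u\ge\frac\de2|\theta_u|-C$. Thus $|\theta_u|$ has bounded mean. Let $\theta^a_i$ be the mean of $\theta$ on the slice $u_a=i$. On this slice $\theta_u-\theta^a_i$ does not depend on~$i$, so its absolute value has bounded mean as well. The mean of $z_u=(1+e^{-\theta_u})^{-1}$ on the slice lies in $[\de,1-\de]$, and Markov's inequality forces $|\theta^a_i|\le C$. Finally, $\theta_u$ equals $\sum_a\theta^a_{u_a}$ minus twice the mean of~$\theta$, so it is bounded.
\end{proof}

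\begin{proof}[Proof of Theorem~\ref{t:pos}]
The first claim follows from Proposition~\ref{p:tame} and Theorem~\ref{t:main}. The second follows from $g_-\le T_-$.
\end{proof}

\section{The integral formula}\label{s:int}

In Sections~\ref{s:int}--\ref{s:near} the triple $\bla$ is $\de$-tame. Note that $\la^a_1\le\tau d^2$.

\subsection{Highest weight vectors}
For a square matrix $k$, let $k_{[s]}$ be its upper left $s\times s$ corner, and put $\Delta_\la(k)=\prod_s(\det k_{[s]})^{\la_s-\la_{s+1}}$. This is the diagonal matrix coefficient of a unit highest weight vector in~$V_\la$. Let $K=U(d_1)\times U(d_2)\times U(d_3)$ with its Haar probability measure. For $k=(k^1,k^2,k^3)\in K$, define
$$
U=k^1\otimes k^2\otimes k^3,\qquad M(U)=1-\ve z(U-1),
$$
$$
\cI(k)\,=\,\bigl(\det M(U)\bigr)^{-\ve}\,\prod_a\Delta_{\la^a}\bigl((k^a)^{-1}\bigr).
$$

\begin{lemma}\label{l:int}
Let $\cD=\prod_a\dim V_{\la^a}$. Then $g_\ve(\bla)=e^\Phi\,\cD\int_K\cI(k)\,dk$.
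\end{lemma}

\begin{proof}
The function $\det(1-\ve wU)^{-\ve}$ is the trace of $wU$ on the symmetric (resp.\ exterior) algebra of~$V$. For $\ve=1$ the series converges since $\|w\|<1$. For diagonal~$x$, Schur orthogonality shows that the integral of $s_\mu(xk)\Delta_\la(k^{-1})$ equals $x^\la/\dim V_\la$ if $\mu=\la$, and vanishes otherwise. Hence
$$
g_\ve(\bla)\,x^\bla\,=\,\cD\int_K\det(1-\ve wU)^{-\ve}\prod_a\Delta_{\la^a}\bigl((k^a)^{-1}\bigr)\,dk.
$$
Now use $1-\ve wU=(1-\ve w)M(U)$ and~\eqref{eq:Phi}.
\end{proof}

The integrand is invariant under the subgroup $K_0$ of triples of scalars with product~$1$. From now on we regard it as a function on $K/K_0$.

\subsection{Taylor expansion}
Let $\fk$ be the space of triples $X=(X^1,X^2,X^3)$ of Hermitian matrices of sizes $d_1,d_2,d_3$. Norms refer to $X^1\oplus X^2\oplus X^3$. Put
$$
\widehat X=X^1\otimes1\otimes1+1\otimes X^2\otimes1+1\otimes1\otimes X^3,\qquad\text{so that }\ \|\widehat X\|_p\le3d^{2/p}\|X\|_p.
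$$
The kernel $\fk_0$ of $X\mapsto\widehat X$ consists of triples of scalars with sum zero. Its orthogonal complement is
$$
\fh=\bigl\{X\in\fk:\ \Tr X^1=\Tr X^2=\Tr X^3\bigr\},\qquad N:=\dim\fh=d_1^2+d_2^2+d_3^2-2.
$$
The orthogonal projection $\Pi$ onto $\fh$ satisfies $\|X-\Pi X\|\le C|X|/\sqrt d\le C\|X\|$.

We use the coordinates $X\mapsto e^{\ii X/\tau}$ on $K/K_0$, where $X\in\fh$. They are injective on $\{\|X\|\le1\}$. The Haar measure is $J(X)\,dX$, where $dX$ is a suitable multiple of the Lebesgue measure on~$\fh$, and
$$
J(X)=\det\frac{\sin(\ad X/2\tau)}{\ad X/2\tau}\ \in[0,1].
$$
Let $f(X)=\log\cI(e^{\ii X/\tau})$ and $h(X)=\log J(X)$ near the origin of~$\fk$. Denote their homogeneous parts, and the associated symmetric multilinear forms, by $f_m$ and~$h_m$.

\begin{lemma}\label{l:taylor}
We have $f_0=f_1=0$ and $f_2=-Q/2$, where
\begin{equation}\label{eq:Q}
\tau^2Q(X)\,=\,\sum_u z_u(1+\ve z_u)\bigl(\widehat X_{uu}\bigr)^2\,+\,2\sum_a\sum_{i<j}q^a_{ij}\,|X^a_{ij}|^2 .
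\end{equation}
The form $Q$ is invariant under translation by $\fk_0$, and $Q(X)\asymp d^2|X|^2$ on~$\fh$. On $\fk$, the polynomial $f_m$ is real for even $m$ and imaginary for odd~$m$, while $h$ is real and even. If $\sum 1/p_i=1$, then for all complex $Y_1,\ldots,Y_m$ we have
\begin{equation}\label{eq:holder}
|f_m(Y_1,\ldots,Y_m)|\le C^md^2\prod_i\|Y_i\|_{p_i},\qquad
|h_m(Y_1,\ldots,Y_m)|\le C^md\prod_i\|Y_i\|_{p_i}.
\end{equation}
\end{lemma}

\begin{proof}
Up to the second order, $-\ve\Tr\log M(e^{\ii\widehat X})$ equals
$$
\ii\Tr z\widehat X-\frac12\sum_{u,v}z_u(1+\ve z_v)|\widehat X_{uv}|^2,
$$
and $\log\Delta_\la(e^{-\ii X})$ equals $-\ii\sum_i\la_iX_{ii}-\frac12\sum_{i<j}(\la_i-\la_j)|X_{ij}|^2$. The linear terms cancel because $z$ has margins~$\bla$. The quadratic terms add up to~\eqref{eq:Q}, because $q^a_{ij}-q^a_{ji}=\la^a_i-\la^a_j$. By tameness, $q^a_{ij}\asymp\tau^2d^2$ and $z_u(1+\ve z_u)\asymp\tau^2$. If $\bar t^a$ denotes the mean of $t^a$, then
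\begin{multline}\label{eq:anova}
\sum_u\bigl(t^1_{u_1}+t^2_{u_2}+t^3_{u_3}\bigr)^2\\
=d_2d_3\sum_i(t^1_i-\bar t^1)^2+d_1d_3\sum_i(t^2_i-\bar t^2)^2+d_1d_2\sum_i(t^3_i+\bar t^1+\bar t^2)^2 .
\end{multline}
This gives $Q(X)\asymp d^2|X|^2$ on~$\fh$. The claim on parity follows from $\cI(k^{-1})=\overline{\cI(k)}$.

Expand the logarithms and exponentials in~$f$, and recall that $\|z\|\le\tau$ and $\tau\ge1$. The determinant contributes to $f_m$ a linear combination of traces $\Tr(A_1\widehat X\cdots A_m\widehat X)$ with $\|A_i\|\le1$, whose coefficients have absolute sum at most~$C^m$. The minors contribute traces $\Tr(A_1X^a\cdots A_mX^a)$ with $\|A_i\|\le1$ and absolute sum at most $C^m\la^a_1/\tau\le C^md^2$. H\"older's inequality gives the first bound in~\eqref{eq:holder}. The second follows in the same way from $\|\ad Y\|_p\le2d^{1/p}\|Y\|_p$.
\end{proof}

In particular, there is a constant $r_0>0$ such that $f$ and $h$ are holomorphic in the complex ball $\|Z\|\le r_0$, and there
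\begin{equation}\label{eq:deriv}
|f(Z)|\le Cd^2|Z|^2,\quad |f'(Z)W|\le Cd^2|Z||W|,\quad |f''(Z)(W,W)|\le Cd^2|W|^2.
\end{equation}
The same bounds hold for $h$, with $d$ in place of~$d^2$.

\subsection{The Gaussian term}
Let $I_0=\int_\fh e^{-Q(X)/2}\,dX$.

\begin{lemma}\label{l:gauss}
We have $e^\Phi\cD I_0=F_\ve(\bla)$, and
\begin{equation}\label{eq:I0}
I_0\,=\,e^{O(d^2)}\,\tau^{-N}\prod_a\bigl(\sqrt{d_a}/d\bigr)^{d_a(d_a-1)}.
\end{equation}
\end{lemma}

\begin{proof}
Put $G_m=1!\,2!\cdots(m-1)!$. In the coordinates $e^{\ii X}$, the Haar measure of $U(m)$ has density $G_m(2\pi)^{-m}\pi^{-\binom m2}$ at the origin, with respect to $\prod dX_{ii}\prod_{i<j}d\re X_{ij}\,d\im X_{ij}$; see~\cite{Mac}. The value of $I_0$ depends neither on the scaling of the coordinates nor on the choice of a complement to~$\fk_0$. Choose the complement $X^1_{11}=X^2_{11}=0$, so that passing to $K/K_0$ removes two factors $(2\pi)^{-1}$. Each off-diagonal entry contributes $\pi/q^a_{ij}$, and we obtain
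$$
I_0\,=\,\det(2\pi B)^{-1/2}\,\prod_a\Bigl(G_{d_a}\prod_{i<j}\frac1{q^a_{ij}}\Bigr).
$$
The first claim now follows from Weyl's formula $\dim V_{\la^a}=G_{d_a}^{-1}\prod_{i<j}(\la^a_i-\la^a_j+j-i)$.

With $t^1_1=t^2_1=0$, the form~\eqref{eq:anova} has determinant $(d_2d_3)^{d_1-1}(d_1d_3)^{d_2-1}(d_1d_2)^{d_3-1}$. Hence
\begin{equation}\label{eq:detB}
\det B\,=\,(\tau d)^{2(d_1+d_2+d_3-2)}\,e^{O(d)}.
\end{equation}
Together with $G_m=m^{m(m-1)/2}e^{O(m^2)}$, this gives~\eqref{eq:I0}.
\end{proof}

\section{Bounds away from the identity}\label{s:far}

\subsection{A pointwise bound}
Let $\psi(\theta)=\log\bigl(1+\tau^2|e^{\ii\theta}-1|^2\bigr)$. This function is even, and $\psi(s+t)\le2\psi(s)+2\psi(t)$. For a unitary operator $U$ on $V$, let $S(U)$ be the sum of $\psi$ over its eigenangles.

\begin{lemma}\label{l:point}
For every unitary $U$ and every operator $E$ with $\|E\|\le c$, we have
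$$
|\det(M(U)+E)|^{-\ve}\,\le\,\exp\bigl(-cS(U)+C\|E\|_1\bigr).
$$
\end{lemma}

\begin{proof}
Write $M=M(U)$ and $W=U-1$, so that $W+W^*=-WW^*$. Suppose first that $\ve=-1$, so $\tau=1$ and $\|M\|\le3$. Then
$$
\Tr(MM^*-1)=-\Tr\bigl(z(1-z)WW^*\bigr)\le-\de^2|W|^2\le-\de^2S(U).
$$
It remains to apply to $M+E$ the general inequality
\begin{equation}\label{eq:amgm}
2\log|\det A|\,\le\,\Tr(AA^*-1).
\end{equation}

Now let $\ve=1$. Then $M=z(P-\ii\im U)$, where $P=z^{-1}+WW^*/2\ge1/\tau$. Thus $\|M^{-1}\|\le1/\de$, and
$$
|\det M|\,=\,\det\bigl(1+zWW^*/2\bigr)\,\det\Bigl(1+\bigl(P^{-1/2}(\im U)P^{-1/2}\bigr)^2\Bigr)^{1/2}.
$$
Replace $z$ by the smaller scalar $\de\tau$. The first factor does not increase. Neither does the second, since $P$ increases, and so $P^{-1/2}(\im U)P^{-1/2}$ is multiplied on both sides by contractions. Therefore
$$
|\det M|^2\,\ge\,\prod_\theta\bigl(1+\de\tau(1+\de\tau)|e^{\ii\theta}-1|^2\bigr)\,\ge\,e^{\de^2S(U)}.
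$$
Finally, $|\det(1+M^{-1}E)|\ge e^{-C\|E\|_1}$ when $\|E\|\le\de/2$.
\end{proof}

\subsection{Localization}
Fix a small $r>0$, and let $\cB=\{X\in\fh:\|X\|_4\le r\}$.

\begin{proposition}\label{p:far}
There is $c_r>0$ such that for all large $d$, the integral of $|\cI|$ over the complement of the image of $\cB$ in $K/K_0$ is at most $e^{-c_rd^2}I_0$.
\end{proposition}

\begin{proof}
\emph{Step 1: large values of $S$.} Let $\theta^a_i$ be the eigenangles of $k^a$, so that
$$
S:=S(U)=\sum_u\psi\bigl(\theta^1_{u_1}+\theta^2_{u_2}+\theta^3_{u_3}\bigr).
$$
By averaging, there is a cell $u$ whose summand is at most $4S/D$, and such that the sum along the line through $u$ in each direction $a$ is at most $4d_aS/D$. Multiply $k$ by the element of $K_0$ which makes $\theta^1_{u_1}=\theta^2_{u_2}=0$. Since $\psi(s+t)\le2\psi(s)+2\psi(t)$, the new angles satisfy
\begin{equation}\label{eq:Sigma}
\Sigma\,:=\,\sum_{a,i}\psi(\theta^a_i)\,\le\,CS/d^2.
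\end{equation}
We have $|\Delta_\la|\le1$ on the unitary group. By Lemma~\ref{l:point}, there is a constant $\kappa>0$ such that for every $C_1$,
$$
|\cI|\le e^{-cC_1d^2}e^{-2\kappa d^2\Sigma}\qquad\text{on the set } \{S>C_1d^2\}.
$$

We integrate this bound by Weyl's integration formula, summing over the $d_1d_2$ choices of $(u_1,u_2)$. Put $\omega_i=e^{\ii\theta^a_i}-1$ and $b_a^2=\kappa d^2\tau^2/d_a$. We have $b_a^2|\omega_i-\omega_j|^2\le(1+b_a^2|\omega_i|^2)(1+b_a^2|\omega_j|^2)$. With Bernoulli's inequality, this gives
$$
\prod_{i<j}|\omega_i-\omega_j|^2\,\le\, b_a^{-d_a(d_a-1)}\exp\Bigl(\kappa d^2\sum_i\psi(\theta^a_i)\Bigr).
$$
Each of the $d_1+d_2+d_3-2$ free angles then contributes $\int_{-\pi}^{\pi} e^{-\kappa d^2\psi(\theta)}d\theta\le C/\tau$. By~\eqref{eq:I0}, the integral of $|\cI|$ over $\{S>C_1d^2\}$ is at most $e^{(C-cC_1)d^2}I_0$. Fix $C_1$ so that this is at most $e^{-d^2}I_0$.

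\smallskip
\emph{Step 2: the remaining set.} If $S\le C_1d^2$, then~\eqref{eq:Sigma} gives a representative $e^{\ii X/\tau}$ with $|X|\le C_0$ and $\|X\|\le\pi\tau$, for some constant~$C_0$. After projecting to $\fh$, we still have $|X|\le C_0$ and $\|X\|\le4\tau$. If $X\notin\cB$, then $\|X\|\ge\|X\|_4^2/|X|\ge r^2/C_0$. Since $J\le1$, it suffices to bound $\int_\cE|\cI(e^{\ii X/\tau})|\,dX$, where
$$
\cE=\bigl\{X\in\fh:\ |X|\le C_0,\ \ r^2/C_0\le\|X\|\le4\tau\bigr\}.
$$

\smallskip
\emph{Step 3: splitting off the large eigenvalues.} Let $T$ be a large integer depending on $\de$ and~$r$, and let $X\in\cE$. With $\theta$ running over the eigenvalues of~$X$, we have
$$
\sum_{s=T+1}^{2T}2^{-s}\sum_{|\theta|>2^{-s}}|\theta|\,\le\,2C_0^2.
$$
So for some $\eta=2^{-s}\le2^{-T}$, the spectral decomposition $X=Y+L$ at the threshold $\eta$ satisfies
$$
\|Y\|\le\eta,\qquad \eta\|L\|_1\le2C_0^2/T,\qquad \operatorname{rank}L\le 16^{T}C_0^2 .
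$$
Write $U=U_YU_L$ accordingly. Then $M(U)=M(U_Y)\bigl(M(U_L)+E\bigr)$, where
$$
E=-\ve\bigl(M(U_Y)^{-1}zU_Y-z\bigr)(U_L-1).
$$
The first bracket has norm at most $C\eta\tau$. Hence $\|E\|\le C\eta$ and $\|E\|_1\le C\eta d^2\|L\|_1$. The matrix $L$ has bounded rank and an eigenvalue $\theta$ with $r^2/C_0\le|\theta|\le4\tau$. So $e^{\ii\theta/\tau}$ is an eigenvalue of $U_L$ of multiplicity at least $cd^2$, and $S(U_L)\ge c_r'd^2$, where $c_r'>0$ does not depend on~$T$.

For the minors, let $k_Y=e^{-\ii Y^a/\tau}$ and $k_L=e^{-\ii L^a/\tau}$. Multiplying in blocks, we get
$$
(k_Yk_L)_{[s]}=(k_Y)_{[s]}\bigl((k_L)_{[s]}+E'\bigr),\qquad \|E'\|_1\le C\eta\|L^a\|_1/\tau^2.
$$
As $(k_L)_{[s]}$ is a contraction, the last bracket has determinant at most $e^{\|E'\|_1}$ in absolute value. The exponents of the minors in $\Delta_{\la^a}$ add up to $\la^a_1\le\tau d^2$. Together with Lemma~\ref{l:point}, this gives
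$$
\bigl|\cI(e^{\ii X/\tau})\bigr|\,\le\,\exp\bigl(\re f(Y)-cc_r'd^2+Cd^2/T\bigr).
$$
By Lemma~\ref{l:taylor}, we have $\re f(Y)\le-Q(Y)/2+C\eta^2d^2$. For $T$ large enough, we conclude that
$$
\bigl|\cI(e^{\ii X/\tau})\bigr|\,\le\,\exp\bigl(-Q(X-L)/2-c_r''d^2\bigr),\qquad c_r''>0.
$$

The matrices $L$ of bounded rank with $|L|\le C_0$ have a $(1/d)$-net of size $e^{O_r(d\log d)}$. Replacing $L$ by the nearest point $L'$ of the net changes $Q(X-L)$ by $O(d)$. For each $L'$ we have $\int_\fh e^{-Q(X-L')/2}dX=I_0$, since $Q$ is invariant under~$\fk_0$. Summing over the net completes the proof.
\end{proof}

\section{The integral near the identity}\label{s:near}

\subsection{Gaussian estimates}
Let $A$ be the symmetric operator on $\fh$ with $Q(X)=\Tr(X\cdot AX)$. Its eigenvalues are of order~$d^2$. We also need to control its inverse in the operator norm of matrices.

\begin{lemma}\label{l:inverse}
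For all $Y\in\fh$, we have $\|A^{-1}Y\|\le Cd^{-2}\|Y\|$.
\end{lemma}

\begin{proof}
By~\eqref{eq:Q}, we can treat the diagonal and off-diagonal parts of $Y$ separately. If $Y=AX$ is diagonal, then $Y^a_{ii}=\tau^{-2}\sum_{u_a=i}z_u(1+\ve z_u)\widehat X_{uu}$. Hence
$$
cd^2|X^a_{ii}|\,\le\,\|Y\|+Cd\|X\|_1\,\le\,\|Y\|+Cd^{3/2}|X|\,\le\,\|Y\|+Cd^{-1/2}|Y|\,\le\, C\|Y\|.
$$

On the off-diagonal part of $Y^a$, the operator $d^2A^{-1}$ multiplies the entry $(i,j)$ by $m_{ij}=p_{\min(i,j),\max(i,j)}$, where $p_{ij}=d^2\tau^2/q^a_{ij}\asymp1$. Let $t_i=\tau(1-x^a_{i+1}/x^a_i)\ge0$. By~\eqref{eq:diff}, the entries of $z$ drop by an amount of order $\tau t_i$ from the slice $i$ to the slice $i+1$. Hence $\sum t_i\le C$.

By the definition of $q^a_{ij}$, it follows that the first differences of $p_{ij}$ in $i$ and in $j$ are $O(t_i)$ and $O(t_j)$, and that the mixed difference is $O(t_it_j)$. The same holds for $m_{ij}$, except that at $i=j$ the mixed difference is $O(t_i)$. Summation by parts now writes $m_{ij}$ as a linear combination of the indicators of the sets $\{i\le s,\ j\le s'\}$, whose coefficients have bounded absolute sum. Multiplying entrywise by such an indicator extracts a submatrix, and does not increase the operator norm.
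\end{proof}

Let $G$ be the Gaussian vector in $\fh$ with density proportional to $e^{-Q/2}$. Its covariance is at most $Cd^{-2}$. We use three standard facts about a real function $P$ on $\fh$, with derivatives taken in the norm~$|\cdot|$. The first two are Gaussian concentration and the Poincar\'e inequality~\cite{BLM}. The third is Chatterjee's inequality~\cite[Thm.~2.2]{Cha}, applied after a linear change of variables.
\begin{enumerate}
\item[(G1)] If $P$ is $L$-Lipschitz, then $\PP\bigl(|P(G)-\EE P(G)|>t\bigr)\le2e^{-cd^2t^2/L^2}$.
\item[(G2)] If $P$ is a polynomial, then $\Var P(G)\le Cd^{-2}\,\EE|\nabla P(G)|^2$.
\item[(G3)] If $P$ is a polynomial and $\Var P(G)=s^2>0$, then the total variation distance from $P(G)$ to the normal law with the same mean and variance is at most
$$
Cs^{-2}d^{-3}\bigl(\EE|\nabla P(G)|^4\bigr)^{1/4}\bigl(\EE\|\nabla^2P(G)\|^4\bigr)^{1/4}.
$$
\end{enumerate}
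For a unit vector $v$, the variable $v^*Gv$ has variance at most $Cd^{-2}$. A net of $e^{O(d)}$ unit vectors gives $\EE\|G\|\le Cd^{-1/2}$, and therefore $\EE\|G\|_4\le Cd^{-1/4}$. By~(G1), every moment of $\sqrt d\,\|G\|$ is bounded, and
\begin{equation}\label{eq:tail}
\PP\bigl(\|G\|>R/\sqrt d\bigr)\le e^{-cR^2d}\qquad\text{for } R\ge C.
\end{equation}

\subsection{The vector field}
Write $f_3=\ii\gamma$, so that $\gamma$ is a real trilinear form. Define a symmetric bilinear map $\beta:\fh\times\fh\to\fh$ and a vector field $\xi$ on $\fh$ by
$$
Q\bigl(\beta(X,Y),W\bigr)=\gamma(X,Y,W)\ \ \text{for all } W\in\fh,\qquad \xi(X)=\beta(X,X)+2\,\EE\beta(G,G).
$$
Its derivative is $\xi'(X)=2\beta(X,\cdot)$. Computing the trace in a $Q$-orthonormal basis, we get $\Tr\xi'(X)=2\,\EE\gamma(X,G,G)$. Therefore
\begin{equation}\label{eq:stein}
Q\bigl(X,\xi(X)\bigr)-\Tr\xi'(X)\,=\,\gamma(X,X,X).
\end{equation}
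This identity will cancel the leading term of the phase.

By~\eqref{eq:holder}, duality of Schatten norms, and Lemma~\ref{l:inverse}, we have
\begin{equation}\label{eq:beta}
\|\beta(X,Y)\|\le C\|X\|\,\|Y\|,\qquad |\beta(X,Y)|\le C\min\bigl\{\|X\|\,|Y|,\ \|X\|_4\|Y\|_4\bigr\}.
\end{equation}
The Hilbert--Schmidt norm of the operator $\beta(Y,\cdot)$ on $\fh$ satisfies
\begin{equation}\label{eq:HS}
\|\beta(Y,\cdot)\|_{\rm HS}^2\,\le\, Cd^2\,\EE|\beta(Y,G)|^2\,\le\, Cd^2|Y|^2\,\EE\|G\|^2\,\le\, Cd\,|Y|^2.
\end{equation}

\subsection{Moving the contour}
For a constant $R\ge1$, let $\rho=R/\sqrt d$ and $\Omega=\{X\in\fh:\|X\|\le\rho\}$. For $X\in\Omega$, define
$$
H(X)=f\bigl(X+\ii\xi(X)\bigr)+\tfrac12Q(X)+h\bigl(X+\ii\xi(X)\bigr)+\Tr\log\bigl(1+\ii\xi'(X)\bigr).
$$

\begin{lemma}\label{l:shift}
Let $r$ be a small enough constant. There are $c,C>0$, independent of $R$, such that for every fixed $R\ge C$ and all large~$d$,
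$$
\Bigl|\,\frac1{I_0}\int_\cB e^{f+h}\,dX\,-\,\EE\bigl[e^{H(G)}\mathbf 1_\Omega(G)\bigr]\Bigr|\,\le\, e^{Cd-cR^2d}.
$$
\end{lemma}

\begin{proof}
Choose a smooth function $\chi:\fh\to[0,1]$ which equals $1$ on $\Omega$, vanishes off $2\Omega$, and has $|\nabla\chi|\le C/\rho$. For large $d$, the set $2\Omega$ lies in the interior of~$\cB$. Put $\zeta=\chi\xi$ and $Z=X+\ii\zeta(X)$. The holomorphic form $e^{f+h}dZ$ is closed, and the homotopy $X+\ii s\zeta(X)$ fixes the boundary of~$\cB$. By Stokes' theorem,
\begin{equation}\label{eq:stokes}
\int_\cB e^{f+h}\,dX\,=\,\int_\cB e^{f(Z)+h(Z)}\det\bigl(1+\ii\zeta'(X)\bigr)\,dX.
\end{equation}
On $\Omega$ the new integrand is $e^{-Q/2+H}$. It remains to bound it on $\cB\setminus\Omega$.

Let $\sigma^2=\|X\|_4^2+d^{-1/2}$. By~\eqref{eq:beta} we have $|\xi|\le C\sigma^2$. Since $\sigma=o(1)$ on $2\Omega$, we get $\|Z\|_4\le2\sigma$ on all of~$\cB$. Now~\eqref{eq:holder} gives
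$$
\re f_2(Z)+\tfrac12Q(X)=\tfrac12Q(\zeta)\le Cd^2\sigma^4,\qquad
\re f_3(Z)\le|f_3(Z)-f_3(X)|\le Cd^2\sigma^4,
$$
$$
\sum_{m\ge4}|f_m(Z)|\le Cd^2\sigma^4,\qquad |h(Z)|\le Cd|Z|^2\le Cd^{3/2}\sigma^2\le Cd^2\sigma^4.
$$
As $\zeta'$ is a real operator, \eqref{eq:amgm} and~\eqref{eq:HS} give
$$
2\log|\det(1+\ii\zeta')|\,\le\,\|\zeta'\|^2_{\rm HS}\,\le\, Cd|X|^2+Cd\sigma^4\,\le\, Cd^2\sigma^4.
$$
So the integrand on the right of~\eqref{eq:stokes} is at most $\exp\bigl(-Q(X)/2+C_2d+C_2d^2\|X\|_4^4\bigr)$ in absolute value, where $C_2$ depends on neither $r$ nor~$R$.

Let $t=(\|G\|_4-\EE\|G\|_4)_+$. When $G\in\cB$, we have $\|G\|_4^4\le C/d+8r^2t^2$. If $r$ is small enough, then (G1) gives
$$
\EE\bigl[\exp(2C_2d^2\|G\|_4^4)\,\mathbf 1_\cB(G)\bigr]\le e^{Cd}.
$$
The lemma follows from the Cauchy--Schwarz inequality and~\eqref{eq:tail}.
\end{proof}

\subsection{The correction term}
For a complex parameter $t$, let $Z_t=tX+\ii t^2\xi(X)$, and expand
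\begin{equation}\label{eq:Ht}
f(Z_t)+\tfrac12t^2Q(X)+t^2h(Z_t)+t^2\Tr\log\bigl(1+\ii t\xi'(X)\bigr)\,=\,\sum_m t^mH_m(X).
\end{equation}
At $t=1$ this is $H(X)$. Each $H_m$ is a polynomial. Clearly $H_m=0$ for $m\le2$, and $H_3=0$ by~\eqref{eq:stein}. For real $t$, both complex conjugation and the substitution $X\to-X$ have the same effect on~\eqref{eq:Ht} as $t\to-t$. Thus $H_4$ and $H_6$ are real, while $H_5$ is imaginary and odd. Define
\begin{equation}\label{eq:Theta}
\Theta(\bla)\,:=\,\EE H_4(G)+\tfrac12\Var H_4(G)+\EE H_6(G).
\end{equation}
By Wick's formula, this is a rational function of the entries of~$z$.

\begin{lemma}\label{l:Hm}
Let $R\ge1$ be arbitrary, and suppose that $\|X\|\le\rho=R/\sqrt d$. Then for all~$m$,
$$
|H_m(X)|+|\nabla H_m(X)|+d^{-1/2}\|\nabla^2H_m(X)\|\,\le\, Cd^3\bigl(CR/\sqrt d\bigr)^m.
$$
\end{lemma}

\begin{proof}
Let $|t|=c/\rho\le c\sqrt d$. By~\eqref{eq:beta} we have $\|\xi(X)\|\le C\rho^2$. So for small $c$ we have $\|Z_t\|\le r_0$, and the operator $t\xi'(X)$ on $\fh$ has norm at most~$1/2$. For a direction $Y$ with $|Y|=1$, \eqref{eq:beta} also gives
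$$
|Z_t|+|tX|\le C\sqrt d,\qquad|\partial_YZ_t|\le C\sqrt d,\qquad|\partial_Y^2Z_t|\le Cd.
$$
By~\eqref{eq:deriv}, each of the first three terms in~\eqref{eq:Ht} is $O(d^3)$, its first derivative along $Y$ is $O(d^3)$, and its second derivative is $O(d^{7/2})$. The last term is $O(|t|^2N)=O(d^3)$. By~\eqref{eq:HS}, its first derivative is $O(|t|^3\sqrt{Nd})=O(d^3)$, and its second derivative is $O(|t|^4d)=O(d^3)$. Now apply Cauchy's estimate in~$t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Apply Lemma~\ref{l:Hm} at $X=G$, with $1+\sqrt d\,\|G\|$ in place of~$R$. This variable has bounded moments. Together with~(G2), we obtain
$$
\EE H_4=O(d),\quad \EE H_6=O(1),\quad \Var H_4=O(1),
$$
$$
\EE|H_5|^2=O(d^{-1}),\quad \Var H_6=O(d^{-2}),
$$
where we used $\EE H_5=0$. In particular, $|\Theta(\bla)|\le C_3d$ for a constant~$C_3$. Now fix $r$ as in Lemma~\ref{l:shift}, and fix $R$ so large that the error in that lemma is at most $e^{-(C_3+1)d}$. By Lemmas~\ref{l:int}, \ref{l:gauss}, \ref{l:shift} and Proposition~\ref{p:far}, it suffices to prove that
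\begin{equation}\label{eq:goal}
\EE\bigl[e^{H(G)}\mathbf 1_\Omega(G)\bigr]\,=\,e^{\Theta(\bla)}\bigl(1+o(1)\bigr).
\end{equation}

Take any sequence of $\de$-tame triples with $d\to\infty$. Passing to a subsequence, we may assume that $\Var H_4\to s^2$. Then $H_4(G)-\EE H_4$ converges in law to the centered normal distribution with variance~$s^2$. Indeed, this is trivial for $s=0$, and for $s>0$ the bound in~(G3) is $O(d^{-3}\cdot d\cdot d^{3/2})=O(d^{-1/2})$.

We have $\PP(G\in\Omega)\to1$, and $\sum_{m\ge7}|H_m|=O(d^{-1/2})$ on~$\Omega$. Hence
$$
W\,:=\,H(G)-\EE H_4-\EE H_6,
$$
defined on the event $G\in\Omega$, has the same normal limit.

By Lemma~\ref{l:Hm}, the function $\re H$ is $O(d)$-Lipschitz on the convex set~$\Omega$. Extend it to $\fh$ with the same Lipschitz constant. By~(G1), the extension has uniformly subgaussian tails about its median. This median is $\EE H_4+\EE H_6+O(1)$, since $W$ converges in law. Therefore $e^W\mathbf 1_\Omega$ is bounded in~$L^2$, and its expectation tends to $e^{s^2/2}$. This proves~\eqref{eq:goal}.
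\end{proof}

\section{Rectangular shapes}\label{s:rect}

\subsection{Proof of Theorem~\ref{t:rect}}
By symmetry, the typical array is constant and equal to~$\al$. So the triple is tame, $\Phi=d^3\varphi_\ve(\al)$, and all $q^a_{ij}$ are equal to $q:=d^2\al(1+\ve\al)$. By~\eqref{eq:detB} we have $\det(2\pi B)=q^{3d-2}e^{O(d)}$. The numerators in~\eqref{eq:F} multiply to $G_d^3$, and
$$
\log G_d=\tfrac12d^2\log d-\tfrac34d^2+O(d).
$$
Therefore
$$
\log F_\ve\,=\,d^3\varphi_\ve(\al)+\tfrac32d^2\log d-\tfrac94d^2-\tfrac12(3d^2-2)\log q+O(d),
$$
and the result follows from Theorem~\ref{t:main}. For $\ve=\al=1$, note that $\varphi_+(1)=\log4$. \qed

\subsection{Comparison with other estimates}
For fixed $\al$, formula~\eqref{eq:hlf} gives
$$
\log\bigl((f^\la)^3/n!\bigr)=(\al-\al\log\al)\,d^3+O(d^2\log d).
$$
The true constant $\varphi_\ve(\al)$ is strictly larger for $\ve=1$ and strictly smaller for $\ve=-1$. So the estimate by dimensions is off by an exponential factor at every density. On the other hand, $e^\Phi=(1+D/n)^n(1+n/D)^D$ for $\ve=1$ is exactly the upper bound in~\cite{PP}.

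\begin{remark}
As $m\to\infty$, Theorem~\ref{t:rect} shows that $g(\la,\la,\la)$ grows like $m^{d^3-3d^2+2}$. The exponent is the dimension of the quotient of the projective space of $V$ by $SL_d\times SL_d\times SL_d$, as it should be.
\end{remark}

\section{Skew shapes}\label{s:skew}

\subsection{General shapes}
For a triple $\bups=(\ups^1,\ups^2,\ups^3)$ of skew shapes of size~$n$, define $g_\ve(\bups)$ by expanding the three skew Schur functions in the Schur basis and extending $g_\ve$ trilinearly. By \cite[Thm.~5.1]{MPP}, the growth rate of the number of standard tableaux of a skew shape with boundedly many rows depends only on the row lengths. The same phenomenon occurs here.

\begin{corollary}\label{c:skew}
Let $\la^a$ be the partition formed by the nonzero row lengths of~$\ups^a$, and suppose that $\bla$ is $\de$-tame. Then
$$
\Phi-O(d^2\log n)\,\le\,\log g_\ve(\bups)\,\le\,\Phi.
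$$
In particular, $\log g_\ve(\bups)\sim\Phi$ as $d\to\infty$.
\end{corollary}

\begin{proof}
Both $s_{\ups^a}-s_{\la^a}$ and $h_{\la^a}-s_{\ups^a}$ are Schur positive. The first claim is in~\cite[\S3]{McN}. The second holds since a Littlewood--Richardson filling remains one when the rows are pulled apart. Hence $g_\ve(\bla)\le g_\ve(\bups)\le T_\ve(\bla)\le e^\Phi$ by~\eqref{eq:upper}.

In~\eqref{eq:F}, the numerators are at least~$1$ and $q^a_{ij}\le2\tau^2d^2$. So Theorem~\ref{t:main} and~\eqref{eq:detB} give the lower bound. Finally, $n\le\tau d^3$ and $\Phi\ge cd^3\log(1+\tau)$.
\end{proof}

\subsection{Disconnected shapes}
When the components are straight shapes, the full formula survives. Number the rows of $\ups^a$ from top to bottom, and use their lengths as margins.

\begin{theorem}\label{t:levi}
Suppose that every connected component of every $\ups^a$ is a straight shape, and that the margins are $\de$-tame. Then $g_\ve(\bups)=F_\ve(\bups)\,e^{O(d)}$, where $F_\ve(\bups)$ is given by~\eqref{eq:F} with the product restricted to pairs of rows in the same component.
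\end{theorem}

\begin{proof}
Replace $K$ and $\fk$ by their block diagonal parts, with one block for each component, and let $N=\dim\fk-2$. By the branching rule, $g_\ve(\bups)$ is the multiplicity of the irreducible $K$-module given by the components. So Lemma~\ref{l:int} holds with $\Delta$ and $\cD$ replaced by products over the blocks. Sections~\ref{s:int}--\ref{s:near} then apply with three changes.

First, in~\eqref{eq:holder} and in Step~3 of Proposition~\ref{p:far}, the minors are estimated in each block, using that all rows have length at most $\tau d^2$. The estimates are then summed over the blocks, by H\"older's inequality in the case of~\eqref{eq:holder}. Second, in Lemma~\ref{l:gauss} and in Step~1, the products over $a$ become products over the blocks, and the size of the block replaces $d_a$ in~\eqref{eq:I0} and in~$b_a$. Third, the off-diagonal part of Lemma~\ref{l:inverse} is applied in each block, where the rows are weakly decreasing.
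\end{proof}

If every component is a single row, then $g_\ve(\bups)=T_\ve(\bla)$. Comparing the two extreme cases, we obtain the closest analogue of~\eqref{eq:hlf}. For $\de$-tame~$\bla$,
$$
g_\ve(\bla)\,=\,T_\ve(\bla)\,\prod_{a=1}^3\,\prod_{i<j}\frac{\la^a_i-\la^a_j+j-i}{q^a_{ij}}\cdot e^{O(d)}.
$$

\section{Final remarks and open problems}\label{s:fin}

\subsection{}
Typical arrays and the tameness condition come from the work of Barvinok and Hartigan on contingency tables~\cite{Bar,BH1,BH2}; see also~\cite{Ben} for three-dimensional arrays. There the integral is over a torus, of dimension only $O(d)$. Pak and Panova~\cite{PP} brought these arrays to Kronecker coefficients. Leake and Zhang~\cite{LZ} recently used similar capacity bounds to approximate Kostka numbers.

\subsection{}
Saddle point asymptotics of multiplicities in fixed rank are well known, see e.g.~\cite{TZ}. The principal minors $\Delta_\la$ play a similar role in Keyl's large deviation theorem~\cite{Keyl}. In the physics literature, Klebanov, Milekhin, Popov and Tarnopolsky~\cite{KMPT} estimated the number of $O(N)^3$-invariant fermionic states by a nonrigorous saddle point argument. Their first two terms have the same form as those in Theorem~\ref{t:rect}.

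Deforming a contour to reduce oscillation is a familiar device in lattice field theory~\cite{ABBW}. Equation~\eqref{eq:stein} is the first order equation for transport of a Gaussian measure, as in~\cite{GS}, used here in an imaginary direction.

\subsection{}
The typical array is the solution of a convex program, and $\Theta(\bla)$ consists of Gaussian moments of bounded degree in $O(d^2)$ variables. Thus Theorem~\ref{t:main} gives a deterministic algorithm which approximates $g_\ve(\bla)$ for $\de$-tame triples within a factor $1+o(1)$, in time polynomial in $d$ and $\log n$. This is consistent with~\cite{IMW}, where the hard instances come from extremal $0/1$ arrays. It would be interesting to know how thin the boundary layer in Theorem~\ref{t:pos} can be made.

\subsection{}
Our proof uses tameness throughout. It does not cover shapes whose rows taper to zero, triples with $d_1,d_2,d_3$ of different orders, or the range $n=o(d^3)$. For $\ve=1$, it also excludes triples in which a few cells of the typical array are much larger than the rest. We expect that $\log g_+(\bla)\sim\Phi$ whenever the $d_a$ are comparable, $n=\Omega(d^3)$ and $\la^a_1=O(n/d)$, but we do not prove this.

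\subsection{}
The method needs $\dim V$ to be much larger than $\dim K$. For this reason it does not apply to the Littlewood--Richardson coefficients of stable shapes considered in~\cite[\S8.3]{MPP}. The condition does hold for the plethysms $\Sym^n(\Sym^k\cc^d)$ with $k\ge3$, where we expect a formula similar to~\eqref{eq:F}.

\end{document}
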